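# Lattices in dimensions three and higher do not have measurable Steinhaus sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be any lattice in $\mathbb R^d$, $d\ge3$. We show that no Lebesgue measurable set contains exactly one point of almost every rotated and translated copy of $\Lambda$. (This was known for lattices similar to an integral lattice, by [KoWo] and [ChMa].) The argument uses no arithmetic. It applies to any fixed positive number of points, and to every separated set $\Lambda$ of positive upper density.

## Introduction and statement of results

Let $\Lambda\subset\mathbb R^d$ be countable and let $k\ge1$ be an integer. A Lebesgue measurable set $E\subset\mathbb R^d$ is a *measurable Steinhaus set* for $\Lambda$, at level $k$, if
$$\#\big(E\cap(x+\rho\Lambda)\big)=k\quad\text{for almost every }(x,\rho)\in\mathbb R^d\times SO(d).\tag{0.1}$$

Steinhaus asked whether a planar set can meet every congruent copy of $\mathbb Z^2$ exactly once. Jackson and Mauldin [JaMa1] constructed such a set using the axiom of choice. Croft [Cr] and Beck [Be] showed that it cannot be both bounded and measurable. See [JaMa2] for a survey, and [KoPa2] for results on sets other than lattices. Our subject is the following form of the question.

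**Problem A.** *Does any lattice in $\mathbb R^d$, $d\ge3$, have a measurable Steinhaus set?*

Kolountzakis and Wolff [KoWo] proved that $\mathbb Z^d$ has none, and Kolountzakis and Papadimitrakis [KoPa1] found a second proof by comparing the ranges of quadratic forms. Mauldin and Yingst [MaYi] took up the problem for other lattices. They extended the second proof to some of them and showed that it cannot reach them all. Chan and Mauldin [ChMa] then gave a negative answer, at level one, for every lattice similar to an integral lattice. All of these proofs rely on the arithmetic of the lattice, and to our knowledge the general case has remained open. We settle it.

**Definition.** A set $\Lambda$ is *separated* if the distances between its distinct points are bounded below by a positive constant. It has *positive upper density* if $\limsup_{R\to\infty}R^{-d}\#(\Lambda\cap B(0,R))>0$.

**Theorem 0.1.** *Let $d\ge3$, and let $\Lambda\subset\mathbb R^d$ be a separated set of positive upper density, for example any lattice of full rank. Then $\Lambda$ has no measurable Steinhaus set at any level.*

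By Poisson summation, the lattice case says that if $0<|E|<\infty$, then $\widehat\chi_E$ cannot vanish on all the spheres about the origin that pass through non-zero points of a lattice. The theorem makes no claim about $d=2$.

The strategy resembles that of the proof by Iosevich, Katz and Tao [IKT] that smooth symmetric convex bodies have no orthogonal basis of exponentials. There, the differences of a spectrum lie on a family of concentric shells. Density forces two translates of this family to overlap heavily inside a ball, and curvature forbids it. Our shells are the spheres whose radii are the distances of $\Lambda$. A distant point of $E$ forces the spheres around it to crowd into a small set, so the families around different points must overlap heavily. Unlike the shells of [IKT], ours become dense at infinity. We therefore measure the overlap with weights, at a scale chosen separately for each sphere.

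Suppose from now on that $\Lambda$ is as in Theorem 0.1 and that (0.1) holds. We may take $E$ to be Borel, and we write $f=\chi_E$. Integrating (0.1) over $x\in B(0,R+t)$, for a suitable $\rho$, gives
$$\#(\Lambda\cap B(0,R))\,|E\cap B(0,t)|\le k|B(0,R+t)|.$$
So $|E|$ is finite, and it is positive since $k\ge1$. Dilate $E$ and $\Lambda$ so that $|E|=k$. We measure the decay of $E$ by
$$m(R)=|E\setminus B(0,R)|,\qquad W(R)=R^{-2}+\sup_{1\le r\le R}(r/R)^2m(r).\tag{0.2}$$
Both functions are non-increasing and tend to zero.

Fix $R_0\ge1$ with $m(R_0)\le\frac14$ and $|B(0,R_0)|>k$. Fix a smooth function $0\le\varphi\le1$ that equals $1$ on $B(0,R_0)$ and is supported in $B(0,R_0+1)$. We measure the roughness of $E$ by
$$e(N)=\int_{|\xi|>N}|\widehat F(\xi)|^2\,d\xi,\qquad F=\varphi f.\tag{0.3}$$
Put $\kappa=1-1/d$. Theorem 0.1 is a consequence of two estimates running in opposite directions.

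**Proposition 0.2.** *For all large $N$,*
$$e(N)\lesssim W(N^\kappa).\tag{0.4}$$

**Proposition 0.3.** *There is $c>0$ such that for all large $L$,*
$$m(L)\lesssim e(cL^\kappa)^3.\tag{0.5}$$

The principle behind Proposition 0.2, that a rapidly decaying Steinhaus set would be too smooth to be a set, is due to Kolountzakis [Ko] and Kolountzakis and Wolff [KoWo]. The main work of this paper is Proposition 0.3.

Let us deduce the theorem. Since $\kappa^2\ge\frac49>\frac25$, the propositions give, for large $L$,
$$m(L)\lesssim W(L^{2/5})^3.\tag{0.6}$$
Choose $L_1\ge1$ so that $W(L^{2/5})\le\frac12$ and $m(L)\le\frac12W(L^{2/5})^{5/2}$ for $L\ge L_1$. Put $L_2=2(1+kL_1^2)$, and choose $\beta\in(0,1]$ with $L_2^{-\beta}\ge\frac12$. Then $W(R)\le R^{-\beta}$ on $[L_1^{2/5},L_2]$. If $R>L_2$ and this bound holds on $[L_1^{2/5},R^{2/5}]$, then $m(r)\le\frac12r^{-\beta}$ for $L_1\le r\le R$, and hence
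$$W(R)\le(1+kL_1^2)R^{-2}+\tfrac12R^{-\beta}\le R^{-\beta}.$$
By induction the bound holds for all large $R$.

By (0.6) and (0.2), a bound $W(R)\lesssim R^{-\beta}$ improves itself to $W(R)\lesssim R^{-\min(2,6\beta/5)}$. After finitely many steps we reach $W(R)\lesssim R^{-2}$. Now (0.4) gives $e(N)\lesssim N^{-4/3}$, and Plancherel's theorem gives $\|F(\cdot+t)-F\|_2^2\lesssim|t|^{4/3}$. Since $f(\cdot+t)-f$ takes only the values $0,\pm1$, its $L^1$ norm on any compact subset of $B(0,R_0)$ is $o(|t|)$. Thus the distributional gradient of $f$ vanishes in $B(0,R_0)$. This is impossible, because $0<|E\cap B(0,R_0)|<|B(0,R_0)|$. Theorem 0.1 follows.

An example shows why a power such as the cube in (0.5) appears. Take $\Lambda=\mathbb Z^3$, a small $\varepsilon$, and a very distant point $y_0$. The points $y$ with $|y-y_0|<\varepsilon$ and $\operatorname{dist}(|y|^2-|y_0|^2,\mathbb Z)<\varepsilon$ fill a set of measure about $\varepsilon^4$. Inside the unit ball, all spheres of radii $\sqrt n$ about these points lie in the set $\{x:\operatorname{dist}(|x-y_0|^2,\mathbb Z)<3\varepsilon\}$, of measure about $\varepsilon$. So distant families of spheres really can crowd into a set of measure $\varepsilon$. We shall show that, for any $\Lambda$, the points of $E$ whose spheres do so have measure $O(\varepsilon^3)$.

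**Notation.** We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $d,k,\Lambda,E$ and fixed cutoff functions. The sphere with centre $y$ and radius $r$ is $S(y,r)$, and $|\cdot|_j$ is $j$-dimensional Hausdorff measure. We put $R_1=R_0+2$, $Q=B(0,R_1)$ and $Q'=B(0,R_1+3)$.

## Proof of Proposition 0.2

We first describe a random copy $\omega$ of $\Lambda$. For a lattice, $\omega=\rho(x+\Lambda)$ with $\rho$ uniform in $SO(d)$ and $x$ uniform in a fundamental domain. The measure $\mathbb P_0$ below is then the law of $\rho\Lambda$.

In general, let $a>0$ be a separation constant for $\Lambda$. Identify $a$-separated sets with their counting measures. They form a compact metrizable space in the vague topology. Let $X$ be the closure of the family of sets $x+\rho\Lambda$. Take $\rho$ uniform and $x$ uniform in $B(0,n)$, and let $\mathbb P$ be a weak limit point of the law of $x+\rho\Lambda$ as $n\to\infty$. It is invariant under translations and rotations.

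For $\psi\in C_c(\mathbb R^d)$, the function $f*\psi$ is continuous and its suprema over the unit lattice cubes are summable. Hence $\omega\mapsto\sum_{z\in\omega}f*\psi(z)$ is continuous on $X$. By (0.1) it equals $k\int\psi$ on a dense subset, and therefore everywhere. So each $\omega\in X$ satisfies $\#(E\cap(\omega-x))=k$ for almost every $x$. By translation invariance,
$$\#(\omega\cap E)=k\quad\mathbb P\text{-almost surely}.\tag{1.1}$$
Since $|E|=k$, the expected number of points of $\omega$ per unit volume is $1$.

The refined Campbell theorem [LaPe, Chapter 9] provides a unique probability measure $\mathbb P_0$, the Palm measure, such that for all Borel $\Phi\ge0$,
$$\mathbb E\sum_{x\in\omega}\Phi(x,\omega)=\int_{\mathbb R^d}\mathbb E_0\,\Phi(x,\omega+x)\,dx.\tag{1.2}$$
It is carried by sets containing $0$, and by uniqueness it is rotation invariant. Define
$$\mu(V)=\mathbb E_0\,\#(\omega\cap V).$$
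This is a radial measure. It has a unit atom at $0$ and no other mass in $B(0,a)$, and $\mu(B(x,1))\lesssim1$ for all $x$. Taking $\Phi(x,\omega)=\psi(x)\#(\omega\cap E)$ in (1.2), we obtain
$$\mu*f=k\quad\text{almost everywhere}.\tag{1.3}$$

Formula (1.2) also gives
$$\iint\psi(x)\overline{\psi(x+v)}\,d\mu(v)\,dx=\mathbb E\Big|\sum_{x\in\omega}\psi(x)\Big|^2\ge0.$$
By the Bochner–Schwartz theorem, $\widehat\mu$ is a positive radial measure. Testing it against translates of a non-negative bump function shows that $\widehat\mu(B(\xi,1))\lesssim1$ for all $\xi$. Finally, (1.3) gives $\widehat f\,\widehat\mu=k\delta_0$, so $\widehat\mu(\{0\})=1$.

Stationary phase enters through a mean square bound of a type familiar from lattice point problems (compare [Hu]).

**Lemma 1.1.** *Let $r\gtrsim1$, and let $\nu$ be a positive radial measure supported in $\{r\le|v|\le2r\}$, with $\nu(B(x,1))\lesssim1$ for all $x$. Then for every $\xi_0$,*
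$$\int_{B(\xi_0,1)}|\widehat\nu|^2\lesssim r^d(1+|\xi_0|)^{1-d}.\tag{1.4}$$

*Proof.* If $|\xi_0|\le2$, take a Schwartz function $\psi$ with $|\widehat\psi|\ge1$ on $B(0,3)$. The integral is at most $\|\nu*\psi\|_\infty\|\nu*\psi\|_1\lesssim r^d$.

Let $|\xi_0|>2$. At a point of length $t\gtrsim1$, the Fourier transform of the normalized measure on the unit sphere equals
$$c_dt^{-(d-1)/2}\cos\big(2\pi t-\tfrac{\pi(d-1)}4\big)+O(t^{-(d+1)/2}).\tag{1.5}$$
Let $\tilde\nu$ be the image of $|v|^{-(d-1)/2}d\nu(v)$ under $v\mapsto|v|$. On $B(\xi_0,1)$ we get
$$|\widehat\nu(\xi)|\lesssim|\xi_0|^{-(d-1)/2}\big|\widehat{\tilde\nu}(|\xi|)\big|+r^{(d-1)/2}|\xi_0|^{-(d+1)/2}.$$
The measure $\tilde\nu$ gives mass $O(r^{(d-1)/2})$ to each unit interval and has total mass $O(r^{(d+1)/2})$. The argument of the first paragraph, on the line and with a modulated $\psi$, shows that $|\widehat{\tilde\nu}|^2$ has integral $O(r^d)$ over every interval of length $2$. This proves (1.4). $\square$

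Now put $R=N^\kappa$, so that $R^d=N^{d-1}$. For $r=2^ja<2R$, $j\ge0$, let $\mu_r$ be the restriction of $\mu$ to $\{r\le|v|<2r\}$. Write $\mu=\delta_0+\sum_r\mu_r+\mu_\infty$, where $\mu_\infty$ is supported in $\{|v|\ge2R\}$. By (1.3),
$$F=k\varphi-\sum_r\varphi\,(\mu_r*f_r)-\varphi\,(\mu_\infty*f).\tag{1.6}$$
Here $f_r=f$ if $r<2R_1$, and otherwise $f_r$ is the restriction of $f$ to $\{|z|\ge r/2\}$. In both cases $(r/R)^2\|f_r\|_2^2\lesssim W(R)$.

The first term of (1.6) is smooth, so it contributes $O(N^{-1})$ to $e(N)^{1/2}$. For the last term, $0\le\mu_\infty*f\le k$ and $\int_Q\mu_\infty*f\lesssim m(R)$, so its $L^2$ norm is $O(m(R)^{1/2})$. For the others, Cauchy–Schwarz gives
$$\big|\widehat\varphi*(\widehat\mu_r\widehat f_r)\big|^2\le\big(|\widehat\varphi|*|\widehat\mu_r|^2\big)\big(|\widehat\varphi|*|\widehat f_r|^2\big).$$
By Lemma 1.1 and the rapid decay of $\widehat\varphi$, the first factor is $O(r^dN^{1-d})=O((r/R)^d)$ on $\{|\xi|>N\}$. The second factor has integral $O(\|f_r\|_2^2)$. Since $d>2$,
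$$e(N)^{1/2}\lesssim N^{-1}+m(R)^{1/2}+\sum_r(r/R)^{d/2-1}W(R)^{1/2}\lesssim W(R)^{1/2}.$$
This is (0.4). $\square$

## Proof of Proposition 0.3

We first estimate the intersection of two spheres. We then use this to bound the set of centres whose spheres crowd into a given small set. Finally we show that almost every distant point of $E$ is such a centre.

For $S=S(y,r)$ put $q_S(z)=(|z-y|^2-r^2)/(2r)$. If $x\in S$ and $n=(x-y)/r$ is the outer normal at $x$, then
$$q_S(z)=n\cdot(z-x)+\frac{|z-x|^2}{2r}.\tag{2.1}$$
For $\alpha>0$ let $S^\alpha=\{z\in Q':|q_S(z)|\le\alpha\}$. The next lemma expresses the fact, also used by Kolasa and Wolff [KlWo], that tangencies of spheres do little harm when $d\ge3$.

**Lemma 2.1.** *Let $S,S'$ be spheres of radii $r,r'\ge10$ whose outer normals make an angle $\vartheta\in(0,\pi/2]$ along $S\cap S'$. Put $\gamma=|1/r-1/r'|$. If $0<\alpha<\vartheta+\gamma$, then*
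$$\frac{|S\cap S'\cap Q|_{d-2}}{\sin\vartheta}\lesssim\frac{|S'\cap S^\alpha|_{d-1}}{\alpha}.\tag{2.2}$$

*Proof.* We may assume that there is a point $x_0\in S\cap S'\cap Q$. If $y,y'$ are the centres, then $S\cap S'$ is a $(d-2)$-sphere of radius
$$s=\frac{rr'\sin\vartheta}{|y-y'|}\le\frac\vartheta\gamma.$$
With $t=\min(s,1)$, the left side of (2.2) is $O(t^{d-2}/\vartheta)$.

Let $w=\min\big(\alpha/(2\vartheta),\sqrt{\alpha/\gamma}\big)$. The hypothesis on $\alpha$ gives $w\le\sqrt2$. If $z\in S'$ is within distance $w$ of a point of $S\cap S'\cap B(x_0,1)$, then $z\in Q'$, and by (2.1)
$$|q_S(z)|=|q_S(z)-q_{S'}(z)|\le\vartheta w+\gamma w^2/2\le\alpha.$$
The set $S\cap S'\cap B(x_0,1)$ contains $\gtrsim\max(1,t/w)^{d-2}$ points that are $2w$-separated. Taking the caps of $S'$ of radius $w$ about them, we get
$$|S'\cap S^\alpha|_{d-1}\gtrsim w^{d-1}\max(1,t/w)^{d-2}.$$
If $w=\alpha/(2\vartheta)$, the right side is at least $\alpha t^{d-2}/(2\vartheta)$. Otherwise, since $d\ge3$, it is at least $w^2t^{d-3}=\alpha t^{d-3}/\gamma\ge\alpha t^{d-2}/\vartheta$. $\square$

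**Lemma 2.2.** *For every $b>0$ there are $L_0$ and $C$ with the following property. If $U\subset Q$ and $Y\subset E\setminus B(0,L_0)$ are Borel sets, and $\mu(U-y)\ge b$ for all $y\in Y$, then $|Y|\le C|U|^3$.*

*Proof.* Constants may now depend on $b$, and $L_0$ is chosen last. Put $\varepsilon=|U|$. Since $|Y|\le k$, we may assume that $\varepsilon$ is small and that $|Y|>0$. By splitting $Y$ into boundedly many pieces, we may also assume that it lies in a narrow cone. Then $x-y$ and $x-y'$ make an angle at most $\pi/2$ whenever $x\in Q$ and $y,y'\in Y$.

*Step 1. Heavy spheres.* Let $u(x)=\mu(Y-x)$. For any Borel set $V$ we have $\int_Vu=\int_Y\mu(V-y)\,dy$. Thus
$$\int_{Q'}u\lesssim|Y|,\qquad\int_Uu\ge b|Y|.\tag{2.3}$$
In particular $\varepsilon>0$. Put
$$\tau=\frac{b|Y|}{2\varepsilon},\qquad H=\{x\in U:u(x)>\tau\}.$$
Then $\int_Hu\ge b|Y|/2$. Since $\mu$ is radial, this says that
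$$\int_Y\int\frac{|S(y,|v|)\cap H|_{d-1}}{|S(y,|v|)|_{d-1}}\,d\mu(v)\,dy\ge\frac{b|Y|}2.$$
Only $v$ in the shell $\big||v|-|y|\big|\le R_1$ contribute, and this shell has $\mu$-measure $O(|y|^{d-1})$.

Call a sphere $S$ *heavy* if its centre is in $Y$ and $|S\cap H|_{d-1}\ge b_1$. For a small constant $b_1>0$, the spheres that are not heavy contribute at most $b|Y|/4$. Since $|S\cap Q|_{d-1}\lesssim1$ for every sphere, there is a constant $b_2>0$ such that
$$\int_Y|y|^{1-d}\,\mu\{v:S(y,|v|)\text{ is heavy}\}\,dy\ge b_2|Y|.\tag{2.4}$$

*Step 2. A scale for each heavy sphere.* For $x\in Q$ define a metric on $Y$ by
$$\Delta_x(y,y')=\left|\frac{x-y}{|x-y|}-\frac{x-y'}{|x-y'|}\right|+\left|\frac1{|x-y|}-\frac1{|x-y'|}\right|.$$
For a heavy sphere $S$ with centre $y$, and for $x\in S\cap Q$, put
$$u_{S,\alpha}(x)=\mu\{v:x+v\in Y,\ \Delta_x(y,x+v)>\alpha\},\qquad D(S,\alpha)=\frac1\alpha\int_{S^\alpha}u.$$
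We claim that
$$\int_{S\cap Q}u_{S,\alpha}\le C_1D(S,\alpha),\tag{2.5}$$
where the integral is with respect to surface measure.

Both sides are linear in $\mu$, and $Y$ is far from $Q'$. So it suffices to prove (2.5) with $\mu$ replaced by surface measure on $S(0,r')$, $r'\ge10$. Write $S'=S(y',r')$. The map $(x,v)\mapsto x+v$ on $S\times S(0,r')$ is a submersion off a null set. By the coarea formula, the left side of (2.5) is at most
$$\int_{\{y'\in Y:\ S\cap S'\cap Q\ne\emptyset,\ \vartheta>0,\ \vartheta+\gamma>\alpha\}}\frac{|S\cap S'\cap Q|_{d-2}}{\sin\vartheta}\,dy'.$$
By Fubini's theorem, $D(S,\alpha)=\alpha^{-1}\int_Y|S'\cap S^\alpha|_{d-1}\,dy'$. Lemma 2.1 now proves (2.5).

Put $\eta=b_1\tau/(4C_1)$. By (2.3), $D(S,\frac18)\le\eta$ when $\varepsilon$ is small. As $\alpha\downarrow0$ we have $u_{S,\alpha}\uparrow u$, because $\mu$ has no atoms away from $0$. Also $\int_{S\cap Q}u\ge b_1\tau>C_1\eta$. By (2.5), $D(S,\alpha)>\eta$ for all sufficiently small $\alpha$. Hence there is a largest number $\alpha(S)\in\{2^{-3},2^{-4},\dots\}$ with $D(S,\alpha(S)/2)>\eta$, and it satisfies
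$$D(S,\alpha(S))\le\eta<D(S,\alpha(S)/2).\tag{2.6}$$

Call $x\in S\cap H$ a *good point* of $S$ if $u_{S,\alpha(S)}(x)<u(x)/2$. By (2.5) and (2.6), the other points of $S\cap H$ have area at most $2C_1\eta/\tau=b_1/2$. So the good points of a heavy sphere have area at least $b_1/2$.

*Step 3. A lower bound from density.* Call a triangle *wide* if its diameter is at most $T$ and all three of its altitudes are at least $32R_1$. Here $T$ is a large constant. Suppose that an $a$-separated set of diameter at most $T$ contains no wide triangle. Then it lies within $32R_1$ of the line through two of its points at maximal distance, so it has $O(T)$ points.

Let $\omega\in X$ and $y\in\omega\cap Y$. For $z\in\omega$ write $S_z=S(y,|z-y|)$, and call $z$ heavy if $S_z$ is heavy. Call $z$ a *base for $y$* if there is a wide triangle $z,z_1,z_2$ of heavy points of $\omega$ with
$$\alpha(S_{z_i})\ge\alpha(S_z),\qquad i=1,2.$$
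Every wide triangle of heavy points contains a base. The heavy points lie in a shell that can be covered by $O((|y|/T)^{d-1})$ sets of diameter $T$. So the number of heavy points that are not bases is $O(|y|^{d-1}T^{2-d})$. As $d\ge3$, we can fix $T$ to make this number at most $\frac12b_2|y|^{d-1}$.

Let $I$ be the expected number of pairs $(x,y)\in\omega\times(\omega\cap Y)$ such that $x$ is both a base for $y$ and a good point of $S_x$. Apply (1.2) to the sum over $y$. Rotating the configuration about $y$ preserves its Palm law and carries bases to bases. By Step 2, a random such rotation carries a given base to a good point of its sphere with probability $\gtrsim|y|^{1-d}$. The expected number of heavy points is the $\mu$-measure in (2.4). Therefore
$$I\gtrsim\int_Y|y|^{1-d}\Big(\mu\{v:S(y,|v|)\text{ is heavy}\}-\tfrac12b_2|y|^{d-1}\Big)dy\gtrsim|Y|.\tag{2.7}$$

*Step 4. An upper bound from geometry.* Fix $x\in H$. Let $Y_x$ be the set of $y\in Y$ such that $S(y,|x-y|)$ is heavy and has $x$ as a good point. Write $\alpha_y=\alpha(S(y,|x-y|))$. Let $p(x)$ be the $\mathbb P_0$-probability that, in the configuration $\omega+x$, the point $x$ is a base for some $y\in(\omega+x)\cap Y_x$. By (1.1) there are at most $k$ choices of $y$ in the definition of $I$. Applying (1.2) to the sum over $x$, we get
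$$I\le k\int_Hp(x)\,dx.\tag{2.8}$$

We show that $p(x)\lesssim\varepsilon^2$. By monotone convergence we may restrict $Y_x$ to those $y$ with $\alpha_y\ge2^{-j}$, provided that the bound does not depend on $j$. We may assume that the restricted set is non-empty, and we choose $y_0$ in it with $\alpha_{y_0}$ minimal. This choice does not depend on $\omega$.

The measure $V\mapsto\mu(V-x)$ on $Y$ has total mass $u(x)$. For each $y\in Y_x$, more than half of this mass lies within $\Delta_x$-distance $\alpha_y$ of $y$. Any two such balls meet, so
$$\Delta_x(y,y_0)\le\alpha_y+\alpha_{y_0}\le2\alpha_y\le\tfrac14.\tag{2.9}$$

Let $r_0,n_0,q_0$ be the radius, the normal at $x$, and the function (2.1) of the sphere $S(y_0,|x-y_0|)$. Let $\nu$ be the image of the measure $u\chi_{Q'}\,dz$ under $q_0$. By (2.3), $\nu$ is a measure on $\mathbb R$ of total mass $O(|Y|)$.

Suppose that $x$ is a base for $y\in Y_x$, with wide triangle $x,z_1,z_2$. Let $r,n,q$ belong in the same way to $S(y,|x-y|)$. Put
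$$S_i=S(y,|z_i-y|),\qquad\alpha_i=\alpha(S_i)\ge\alpha_y,\qquad v_i=z_i-x.$$
By (2.1) and (2.9), $|q-q_0|\lesssim\alpha_y$ on $Q'\cup\{z_1,z_2\}$. For $z\in S_i^{\alpha_i/2}$ we have
$$|q(z)-q(z_i)|=\frac{|z_i-y|}r\,|q_{S_i}(z)|\le\alpha_i,$$
and hence $|q_0(z)-q_0(z_i)|\le C_2\alpha_i$ for a constant $C_2$. By (2.6), the interval of radius $C_2\alpha_i$ about $q_0(z_i)$ has $\nu$-measure greater than $\eta\alpha_i/2$.

Let $J\subset\mathbb R$ be the set where the Hardy–Littlewood maximal function of $\nu$ exceeds $\eta/(4C_2)$. This set does not depend on $\omega$, and the weak type inequality gives $|J|\lesssim|Y|/\eta\lesssim\varepsilon$. We have shown that
$$n_0\cdot v_i+\frac{|v_i|^2}{2r_0}\in J,\qquad i=1,2.\tag{2.10}$$

Next let $P$ be the orthogonal projection onto the span of $v_1,v_2$. The three spheres about $y$ all meet $Q$, so their radii differ by at most $2R_1$. For large $L_0$ this gives $|q(z_i)|\le3R_1$, and then (2.1) gives $|n\cdot v_i|\le4R_1$. The vectors of the basis dual to $v_1,v_2$ have lengths reciprocal to two of the altitudes, hence at most $1/(32R_1)$. Thus $|Pn|\le\frac14$, and by (2.9)
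$$|Pn_0|\le\tfrac12.\tag{2.11}$$

It remains to bound the $\mathbb P_0$-probability that $\omega$ contains a wide triangle $0,v_1,v_2$ satisfying (2.10) and (2.11). Since $\mathbb P_0$ is rotation invariant, we may replace $n_0$ in these two conditions by an independent, uniformly distributed unit vector $\theta$, keeping $J$ and $r_0$ fixed.

For each $\omega$ there are $O(1)$ wide triangles with a vertex at $0$. For each of them, $P\theta$ has density proportional to $(1-|p|^2)^{(d-4)/2}$ on the unit disc, and this is bounded for $|p|\le\frac12$. Also $|v_1\wedge v_2|\ge1$. So on the event $|P\theta|\le\frac12$, the pair $(\theta\cdot v_1,\theta\cdot v_2)$ has bounded density in $\mathbb R^2$. Condition (2.10) confines this pair to a translate of $J\times J$. Hence $p(x)\lesssim|J|^2\lesssim\varepsilon^2$.

Combining this with (2.7) and (2.8), we obtain $|Y|\lesssim|H|\varepsilon^2\le\varepsilon^3$. $\square$

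We can now prove (0.5). Let $N=cL^\kappa$, where $c$ is a small constant. Let $0\le\psi\le1$ be smooth and radial, equal to $1$ on $B(0,1)$, and supported in $B(0,2)$. Define $G$ by $\widehat G(\xi)=\psi(\xi/N)\widehat F(\xi)$. Then
$$\|F-G\|_2^2\le e(N),\qquad\|G\|_\infty\lesssim1,\qquad|G(z)|\lesssim N^{-1}(1+|z|)^{-d-1}\quad(z\notin Q).\tag{2.12}$$

We have $\mu*G=F*K$, where $K$ is the inverse Fourier transform of $\psi(\xi/N)\,d\widehat\mu(\xi)$. Split this measure into its atom at $0$, its part in $\{0<|\xi|<1\}$, and its parts in the dyadic shells $\{r\le|\xi|<2r\}$ with $1\le r\le2N$. This gives
$$K=1+K_0+\sum_rK_r.$$
The function $K_0$ does not depend on $N$, and it tends to zero at infinity by (1.5) and dominated convergence. For $|y|\ge L$, Lemma 1.1 gives
$$\sum_r\|K_r\|_{L^2(y-Q)}\lesssim N^{d/2}L^{(1-d)/2}=c^{d/2}.$$
If $c$ is small and $L$ is large, it follows that
$$\mu*G(y)\ge\int F-\tfrac14\ge k-\tfrac12\qquad(|y|\ge L).\tag{2.13}$$

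Let $Y$ be the set of $y\in E\setminus B(0,L)$ at which (1.3) holds, so that $|Y|=m(L)$. At such a point the atom of $\mu$ contributes $1$ to $\mu*f$ and nothing to $\mu*F$. Hence $\mu*F(y)\le k-1$, and (2.13) gives
$$\mu*|F-G|(y)\ge\tfrac12\qquad(y\in Y).\tag{2.14}$$

Choose $c_0>0$ with $c_0\sup_y\mu(Q-y)\le\frac18$, and put
$$U=\{z\in Q:|F(z)-G(z)|>c_0\}.$$
The set $Q\setminus U$ contributes at most $\frac18$ to (2.14). By (2.12), so does the complement of $Q$ when $L$ is large. Since $F-G$ is bounded, there is $b>0$, independent of $L$, such that $\mu(U-y)\ge b$ for all $y\in Y$. Chebyshev's inequality gives $|U|\lesssim e(N)$. By Lemma 2.2,
$$m(L)=|Y|\lesssim|U|^3\lesssim e(cL^\kappa)^3.\qquad\square$$
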